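\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{CM}{Chandgotia--Meyerovitch Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\id}{\mathrm{id}}

\title[Almost Lipschitz models]{Almost Lipschitz volume-preserving models \\ for all aperiodic transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every aperiodic probability-preserving transformation is known to be isomorphic to a volume-preserving homeomorphism, but not always to a smooth one. We show that on any closed connected manifold of dimension at least two the homeomorphism can be chosen so that it and its inverse have modulus of continuity $Ct|\log t|^{\kappa}$, where $\kappa$ depends only on the dimension. This solves the realization problem in every H\"older class of exponent less than one, and the logarithm cannot be removed. We also prove that the models of any given transformation approximate every smooth volume-preserving diffeomorphism in all these H\"older topologies.
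\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background.}
A question going back to von Neumann~\cite{vN} asks which abstract measure-preserving transformations occur as volume-preserving maps of compact manifolds. Let $T$ be an invertible measure-preserving transformation of a standard probability space $(X,\nu)$, and let $M$ be a compact manifold with a smooth positive probability density $\mu$. A {\it model\/} of $T$ on $(M,\mu)$ is a $\mu$-preserving homeomorphism $F$ of $M$ such that $(M,\mu,F)$ is measurably isomorphic to $(X,\nu,T)$. The {\it realization problem\/}, in a given regularity class, is to decide which $T$ have a model in that class.

For diffeomorphisms, Kushnirenko~\cite{Ku} showed that finite entropy is necessary. The same is true for Lipschitz maps~\cite[Theorem 3.2.9]{KH}. Many smooth models have been built by the method of Anosov and Katok~\cite{AK}, but a recent preprint~\cite{OAI} constructs an ergodic transformation of zero entropy with no $C^\infty$ model in any dimension.

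For homeomorphisms the answer is positive. Lind and Thouvenot~\cite{LT} found a model on the two-torus for every aperiodic ergodic transformation of finite entropy. The hypotheses of ergodicity and finite entropy were removed in~\cite[Theorem 1.4]{CM}.

\begin{CM}
Every aperiodic transformation has a model on the torus $\mathbb{T}^d$, $d\geq2$, with Lebesgue measure.
\end{CM}

Both proofs first realize $T$ by an invariant measure of full support for a suitable homeomorphism. They then carry that measure to the volume by the theorem of Oxtoby and Ulam~\cite{OU}. This change of coordinates comes with no modulus of continuity. To our knowledge it has remained open whether general models can be made H\"older continuous, for any positive exponent, even when the entropy is zero.

Dynamics between the continuous and the Lipschitz categories was studied by de Faria, Hazard and Tresser~\cite{FHT}, who proved that infinite topological entropy is generic in certain spaces of H\"older and Sobolev homeomorphisms. (See~\cite{AABT,JM} for later genericity results.) Their key idea is that a move with a controlled Lipschitz constant becomes H\"older-small when it is performed at a small scale, and that many such moves, with disjoint supports, cost no more than one. In~\cite[Appendix A]{FHT} they place a horseshoe with Lipschitz constant of order $n^p$ at the scale $2^{-n}$, for every $n$, and obtain a homeomorphism with modulus of continuity $t|\log t|^p$. Here we apply this idea to the realization problem. The horseshoes are replaced by volume-preserving permutations of cubes, chosen according to the statistics of $T$.

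\subsection{Summary of results.}
Throughout, $M$ is a closed connected smooth manifold of dimension $d\geq2$, and $\mu$ is a smooth positive probability density on $M$. We embed $M$ in a Euclidean space and write $d_M$ for the induced Riemannian distance. The transformation $T$ is {\it aperiodic\/}, meaning that its periodic points form a null set. For ergodic $T$ this only says that $\nu$ has no atoms, which is necessary for a model to exist. Put
\[
\omega_\kappa(t)=t\,\bigl(\log(e+1/t)\bigr)^{\kappa}.
\]

\begin{maintheorem}[Almost Lipschitz Realization]\label{thm:A}
There is a constant $\kappa=\kappa(d)$ such that every aperiodic transformation $T$ has a model $F$ on $(M,\mu)$ satisfying, for some $C>0$ and all $x,y\in M$,
\[
d_M\bigl(F^{\pm1}(x),F^{\pm1}(y)\bigr)\leq C\,\omega_\kappa\bigl(d_M(x,y)\bigr).
\]
In particular, $F$ and $F^{-1}$ are $\alpha$-H\"older for every $\alpha<1$.
\end{maintheorem}

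No assumption is made on the entropy of $T$. Since a transformation of infinite entropy has no Lipschitz model, one cannot take $\kappa=0$, and we obtain the exact threshold in the H\"older scale.

\begin{corollary*}
Let $0<\alpha\leq1$. All aperiodic transformations have bi-$\alpha$-H\"older models on $(M,\mu)$ if and only if $\alpha<1$.
\end{corollary*}

The models are also plentiful. For a map $G$ from $M$ to the ambient Euclidean space, let
\[
\|G\|_\kappa=\sup_x|G(x)|+\sup_{x\neq y}\frac{|G(x)-G(y)|}{\omega_\kappa(d_M(x,y))}.
\]
Up to a constant, this norm dominates the $C^\alpha$-norm for each $\alpha<1$.

\begin{maintheorem}[Density of Models]\label{thm:B}
Let $f$ be a $\mu$-preserving $C^\infty$ diffeomorphism of $M$ and let $\eta>0$. The model in Theorem~\ref{thm:A} can be chosen so that
\[
\|F-f\|_\kappa+\|F^{-1}-f^{-1}\|_\kappa<\eta .
\]
\end{maintheorem}

Thus odometers, $K$-automorphisms that are not Bernoulli, the Bernoulli shift of infinite entropy and the example of~\cite{OAI} all occur as H\"older-small area-preserving perturbations of the identity of the two-sphere.

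\subsection{Structure of the paper.}
Part I contains the ergodic theory. We define itineraries, which are approximate conjugacies from $T$ to a homeomorphism. We then show how to refine a finite coding of $T$ so that the dynamics becomes a product of two automorphisms of trees with polynomial branching.

In Part II these trees are realized by nested cubes. This gives an Improvement Theorem, which lowers the scale of an itinerary exponentially at a polynomial cost in the Lipschitz constant. Theorems~\ref{thm:A} and~\ref{thm:B} follow by iteration. Section~\ref{sec:remarks} lists some questions. The volume-preserving perturbations, with the polynomial bounds that we need, are constructed in Appendices~\ref{app:moves} and~\ref{app:cubes}.

\subsection{Notation and terminology.}
The symbol $O(1)$ stands for a positive constant that depends {\it only on $d$}. The letter $\Lambda$ denotes an integer larger than a threshold $\Lambda_0$. This threshold depends on $M$, $\mu$, $d_M$ and the coordinates fixed in Section~\ref{sec:prelimI}, and it is so large that the finitely many constants arising from these data can be absorbed into $\Lambda$.

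For homeomorphisms $f,g$ of $M$ we write
\[
d_0(f,g)=\sup_x\max\bigl\{d_M(f(x),g(x)),\,d_M(f^{-1}(x),g^{-1}(x))\bigr\}.
\]
The {\it bi-Lipschitz constant\/} of $f$ is the larger of the Lipschitz constants of $f$ and $f^{-1}$. Finally, we set
\[
Y=X\times[0,1),\qquad \lambda=\nu\times\mathrm{Leb},\qquad S=T\times\id .
\]
A {\it rectangle\/} in $Y$ is the product of a measurable set and an interval. Functions on $X$ are also regarded as functions on $Y$, and invariant null subsets of $X$ are discarded without comment.

\section{Part I -- Codings}

\subsection{Preliminaries.}\label{sec:prelimI}

\subsubsection*{Grids.}
We fix smooth embeddings $\chi_1,\dots,\chi_{n_0}\colon[0,1]^d\to M$ whose images cover $M$ and have disjoint interiors, and such that $\chi_i^*\mu=\mathrm{Leb}/n_0$.

To obtain them, take a smooth triangulation of $M$ and cut each simplex into $d+1$ pieces, according to which barycentric coordinate is largest. The ratios of the other coordinates to the largest one identify each piece with $[0,1]^d$. Some smooth positive probability density gives the pieces equal mass. By Moser's theorem~\cite{Mo}, a diffeomorphism of $M$ carries that density to $\mu$. Finally, reparametrize each cube using the successive conditional distribution functions of its coordinates, which makes the density constant.

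For $1/\delta\in\mathbb{N}$, divide $[0,1]^d$ into closed cubes of side $\delta$. Their images under the $\chi_i$ are the {\it cells\/} of the {\it grid\/} $\cC(\delta)$. Every cell has measure
\[
v=v(\delta)=\delta^d/n_0 .
\]
More generally, a {\it cube\/} in $M$ is the image of an axis-parallel cube under some $\chi_i$. For $0<a\leq1$, we write $aC$ for the cube concentric with $C$ and $a$ times as wide. A map from one cube onto another is {\it rigid\/} if it is a Euclidean isometry in these coordinates.

\subsubsection*{Itineraries.}
Let $f$ be a $\mu$-preserving homeomorphism. For $C,C'\in\cC(\delta)$ write $C\to C'$ if $f(C)\cap C'\neq\emptyset$.

\begin{lemma}\label{lem:paths}
Let $K$ be the number of cells. From any cell to any cell there is a directed path with exactly $K$ edges.
\end{lemma}

\begin{proof}
Let $E\neq M$ be a non-empty union of cells. The cells that meet the compact set $f(E)$ cover a neighbourhood of it. As $M$ is connected, this neighbourhood has measure greater than $\mu(f(E))=\mu(E)$. So the number of cells that can be reached in exactly $n$ steps from a given cell increases strictly with $n$ until it equals $K$. After that it remains equal to $K$.
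\end{proof}

\begin{definition}
A {\rm $\delta$-itinerary} for $f$ is a measurable map $\xi\colon X\to\cC(\delta)$ such that $\xi(x)\to\xi(Tx)$ for almost every $x$ and, for all cells $C$ and $C'$,
\begin{equation}\label{eq:itin}
\nu\{\xi=C,\ \xi\circ T=C'\}\leq\mu(C\cap f^{-1}C')+v^3 .
\end{equation}
\end{definition}

Summing over the $1/v$ cells $C'$ gives
\begin{equation}\label{eq:marginal}
\nu\{\xi=C\}\leq(1+v)\,\mu(C).
\end{equation}

\subsection{The Recoding Lemma.}
The next lemma turns a randomized coding that accounts for most of the volume into an itinerary. It uses the classical technique of painting names on towers; compare~\cite{AP}. We need the following case of Alpern's multiple tower theorem~\cite{Al,EP}: for every $H\geq1$, an aperiodic system is, up to a null set, the disjoint union of two Rokhlin towers, of heights $H$ and $H+1$.

\begin{lemma}[Recoding Lemma]\label{lem:recoding}
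Let $f$ be a $\mu$-preserving homeomorphism and let $0<\varepsilon\leq1$. Let $\Phi\colon Y\to\cC(\delta)$ be constant on the atoms of a finite partition into rectangles. Assume that, for all $C$ and $C'$,
\begin{equation}\label{eq:domination}
(1-\varepsilon)\,\lambda\{\Phi=C,\ \Phi\circ S=C'\}\leq\mu(C\cap f^{-1}C').
\end{equation}
Then for each $\eta>0$ there is a $\delta$-itinerary $\xi$ for $f$ such that $\xi(x)\in\Phi(\{x\}\times[0,1))$ for all $x$ outside a set of measure at most $\varepsilon+\eta$.
\end{lemma}

Taking $\varepsilon=1$, we see that $f$ has $\delta$-itineraries for every grid.

\begin{proof}
Let $\varepsilon\, r(C,C')$ be the right side of~\eqref{eq:domination} minus the left side. Then $r$ is a probability distribution on pairs of cells, and its two marginals agree. Hence it is the law of $(Z_0,Z_1)$ for a stationary Markov chain $(Z_i)$.

Let $K$ be the number of cells. Choose $H$ with $K/H\leq\min(\eta,v^3)$, and take towers of heights $H$ and $H+1$ as above. Consider either tower, with base $B$ and height $h$. To $x\in B$ associate a random marked word, as follows. With probability $1-\varepsilon$ it is $(\Phi(T^ix,\tau))_{0\leq i<h}$, with $\tau$ uniform in $[0,1)$, and it is marked {\it old\/}. With probability $\varepsilon$ it is $(Z_i)_{0\leq i<h}$, and it is marked {\it new\/}.

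The law of this marked word is constant on the atoms of a finite partition of $B$. Since $\nu$ is non-atomic, we can assign a marked word to each $x\in B$ so that on each of these atoms the assignment has exactly the prescribed law. Let $\xi_0(T^ix)$ be the $i$th letter of the word assigned to $x$. The columns with new words have total measure $\varepsilon$. For $0\leq i\leq h-2$, the set $T^iB\cap\{\xi_0=C,\ \xi_0\circ T=C'\}$ has measure
\[
(1-\varepsilon)\,\lambda\bigl((T^iB\times[0,1))\cap\{\Phi=C,\ \Phi\circ S=C'\}\bigr)+\varepsilon\,\nu(B)\,r(C,C').
\]
The sum of these numbers over both towers and all such $i$ is at most $\mu(C\cap f^{-1}C')$. In particular $\xi_0(x)\to\xi_0(Tx)$ almost everywhere off the two top levels.

Now use Lemma~\ref{lem:paths} to redefine $\xi_0$ on the top $K-1$ levels of each column, so that the last retained letter is joined by a path to the first letter of the next column. The result $\xi$ satisfies $\xi(x)\to\xi(Tx)$ almost everywhere. The pairs $(\xi,\xi\circ T)$ and $(\xi_0,\xi_0\circ T)$ agree off the top $K$ levels, and these levels have measure at most $K/H$. This gives both~\eqref{eq:itin} and the last assertion.
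\end{proof}

\subsection{The Slicing Lemma.}
The cylinder sets of a process can have very different measures, while our cells all have the same measure. We use the extra coordinate in $Y$ to cut the cylinders into pieces that fit the cells. It is essential that the branching numbers $b_n$ below need only grow polynomially.

\begin{lemma}[Slicing Lemma]\label{lem:slicing}
Let $L\geq8$. Let $\cQ$ be a finite partition of $X$ into atoms of measure at most $w$, each of which meets at most $L$ atoms of $T\cQ$ and at most $L$ atoms of $T^{-1}\cQ$. Let $b_n\geq(Ln)^7$ be integers, for $n\geq1$. Then there are finite partitions $\cR_1=\cQ\times[0,1),\cR_2,\cR_3,\dots$ of $Y$ into rectangles such that
\begin{enumerate}
\item[(i)] $\cR_{n+1}$ refines both $\cR_n$ and $S^{-1}\cR_n$, and cuts each of their atoms into at most $b_n$ pieces;
\item[(ii)] each atom of $\cR_{n+1}$ has measure at most $(1+1/L)\,w/(b_1\cdots b_n)$.
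\end{enumerate}
\end{lemma}

\begin{proof}
{\sl Setup:\/}
A {\it word\/} is a non-empty sequence $u=a_0\dots a_{n-1}$ of atoms of $\cQ$ with $a_i\cap T^{-1}a_{i+1}\neq\emptyset$ for all $i$. Its length is $|u|=n$ and its cylinder is $[u]=\bigcap_iT^{-i}a_i$. A word has at most $L$ one-letter extensions on each side. Subwords consist of consecutive letters, and are counted according to their position. Let $\bar\nu(u)=\nu[u]$ if $|u|\geq2$, and let $\bar\nu(u)=w$ if $|u|=1$. Put
\[
\theta_n=\frac1{L^3n^2},\qquad \varepsilon_n=2L\theta_n=\frac2{(Ln)^2}.
\]

\smallskip\noindent
{\sl A regular majorant:\/}
For $|u|=n$ define
\[
m(u)=\sum_{u'}\bar\nu(u')\,\theta_{|u'|}\theta_{|u'|+1}\cdots\theta_{n-1},
\]
where $u'$ runs over the subwords of $u$ and an empty product equals one. Then $m(u)\geq\nu[u]$. We claim that
\begin{equation}\label{eq:majorant}
m(ua)\geq\theta_n\,m(u),\qquad \sum_am(ua)\leq(1+\varepsilon_n)\,m(u).
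\end{equation}
Indeed, separating the subwords of $ua$ that contain its last letter, we have
\[
m(ua)=\theta_nm(u)+w\,\theta_1\cdots\theta_n+\sum_{u'\text{ suffix of }u}\bar\nu(u'a)\,\theta_{|u'|+1}\cdots\theta_n .
\]
The second term is at most $\theta_nm(u)$. The third term, summed over $a$, is at most $m(u)$, because $\sum_a\bar\nu(u'a)\leq\bar\nu(u')$ and $(\theta_n)$ is decreasing. This proves~\eqref{eq:majorant}. By symmetry, the same inequalities hold for the left extensions $au$.

\smallskip\noindent
{\sl Construction of the partitions:\/}
Let $w_1=w$ and $w_{n+1}=(1+2\varepsilon_n)w_n/b_n$. For $|u|=n$ put $\ell(u)=w_n/m(u)$. Since $b_n\theta_n\geq2$, the first inequality in~\eqref{eq:majorant} shows that $\ell(u)\leq\ell(u')$ whenever $u'$ is a subword of $u$.

Given $u$, cut $[0,1)$ at all the integer multiples of $\ell(u')$, for all subwords $u'$ of $u$. Let $\cR_n$ consist of the non-empty rectangles $[u]\times I$, where $|u|=n$ and $I$ is one of the resulting half-open intervals. For $n=1$ we have $\ell(u)=1$, so $\cR_1=\cQ\times[0,1)$. Clearly $\cR_{n+1}$ refines $\cR_n$ and $S^{-1}\cR_n$. As $|I|\leq\ell(u)$, the atoms of $\cR_n$ have measure at most $w_n$. This gives (ii), because $\prod_n(1+2\varepsilon_n)\leq1+1/L$.

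\smallskip\noindent
{\sl Number of pieces:\/}
Fix an atom $[u]\times I$ of $\cR_n$ and an extension $ua$. Let $u^*$ be $ua$ with its first letter removed. If $n\geq2$, then $u$ and $u^*$ are one-letter extensions of a common word $u^\circ$, and so
\[
m(u^*)\leq2m(u^\circ)\leq2m(u)/\theta_n .
\]
If $n=1$, then $m(u^*)=m(u)$. In both cases $\ell(u^*)\geq\theta_n\ell(u)/2$.

Every proper subword $u'$ of $ua$ is a subword of $u$ or of $u^*$. Hence $\ell(u')\geq\theta_n|I|/2$, and $u'$ contributes at most $3/\theta_n$ cuts to $I$. There are at most $2n^2$ proper subwords. The word $ua$ itself contributes at most $1+|I|/\ell(ua)$ cuts. Therefore the number of atoms of $\cR_{n+1}$ in $[u]\times I$ is at most
\[
\sum_a\Bigl(\frac{|I|\,m(ua)}{w_{n+1}}+\frac{8n^2}{\theta_n}\Bigr)
\leq\frac{1+\varepsilon_n}{1+2\varepsilon_n}\,b_n+8(Ln)^4
\leq b_n-\frac{b_n}{(Ln)^2}+8(Ln)^4\leq b_n .
\]
The atoms of $S^{-1}\cR_n$ are treated in the same way, using left extensions.
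\end{proof}

\subsection{The Factorization Lemma.}
Automorphisms of a locally finite rooted tree act isometrically on its boundary, so one of them alone cannot represent a general transformation. Two of them, acting on staggered levels, will suffice. A similar device appears in the block representations of reversible cellular automata~\cite{Ka}.

Let $\Omega_0,\Omega_1,\dots$ be finite sets, with {\it parent\/} maps $\Omega_{n+1}\to\Omega_n$ that are exactly $b_n$-to-one. We say that a map defined on $Y$ {\it labels\/} a partition if its non-empty level sets are the atoms of that partition.

\begin{lemma}[Factorization Lemma]\label{lem:factor}
Let $(\cR_n)_{n\geq1}$ satisfy Lemma~\ref{lem:slicing}{\rm(i)}. Let $\Phi_0\colon Y\to\Omega_0$ be a map, let $\Phi_1\colon Y\to\Omega_1$ label $\cR_1$, and let $\sigma$ be a permutation of $\Omega_1$. Assume that, for all $y$, the element $\Phi_1(y)$ is a child of $\Phi_0(y)$ and $\sigma\Phi_1(y)$ is a child of $\Phi_0(Sy)$. Then these data extend to maps $\Phi_n,\Psi_n\colon Y\to\Omega_n$ and permutations $\pi_n$ of $\Omega_n$, for $n\geq0$, with $\pi_0=\id$ and $\pi_1=\sigma$, such that
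\begin{enumerate}
\item[(i)] $\Phi_n$ labels $S^{\lfloor n/2\rfloor}\cR_n$ and $\Psi_n$ labels $S^{\lceil n/2\rceil}\cR_n$, for $n\geq1$;
\item[(ii)] $\Phi_{n+1}(y)$ is a child of $\Phi_n(y)$, and $\Psi_{n+1}(y)$ is a child of $\Psi_n(y)$;
\item[(iii)] $\pi_{n+2}$ maps the grandchildren of each $C\in\Omega_n$ to the grandchildren of $\pi_nC$;
\item[(iv)] $\pi_n\circ\Phi_n=\Psi_n\circ S$ for odd $n$, and $\pi_n\circ\Psi_n=\Phi_n$ for even $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\Psi_0=\Phi_0$ and $\Psi_1=\sigma\circ\Phi_1\circ S^{-1}$. In each of the two sequences of partitions in (i), the term of index $n+1$ refines the term of index $n$ and cuts each atom into at most $b_n$ pieces. So we may label the pieces of an atom by distinct children of its label. This gives (i) and (ii).

Suppose that $n\geq2$ and that $\pi_{n-2}$ has been defined. If $n$ is odd, then $\Phi_n$ and $\Psi_n\circ S$ label the same partition. If $n$ is even, then $\Psi_n$ and $\Phi_n$ do. Hence (iv) defines an injection $\pi_n$ on a subset of $\Omega_n$. By (ii), and by (iv) for $n-2$, it sends grandchildren of $C\in\Omega_{n-2}$ to grandchildren of $\pi_{n-2}C$. All elements of $\Omega_{n-2}$ have the same number of grandchildren, so the injection extends to a permutation satisfying (iii).
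\end{proof}

\section{Part II -- H\"older Models}

\subsection{Preliminaries.}\label{sec:prelimII}
Our intermediate maps are not smooth everywhere. We keep track of the following weaker property.

\begin{definition}
A homeomorphism $f$ of $M$ is {\rm $(\Lambda,\delta)$-tame} if its bi-Lipschitz constant is at most $\Lambda$, and every ball of radius $\rho\leq\delta$ contains a ball of radius $\rho/\Lambda$ on which $f$ is $C^\infty$ and $\|\nabla df\|\leq\Lambda/\delta$.
\end{definition}

Tameness is preserved when $\Lambda$ is increased or $\delta$ is decreased. Also, a $(\Lambda,\delta)$-tame map is $(k\Lambda,k\delta)$-tame for $k\geq1$.

\begin{lemma}[Composition Principle]\label{lem:composition}
If $f$ and $g$ are $(\Lambda,\delta)$-tame, then $g\circ f$ and $f^{-1}$ are $(\Lambda^4,\delta)$-tame.
\end{lemma}

\begin{proof}
A ball of radius $\rho\leq\delta$ contains a ball of radius $\rho/\Lambda$ which is good for $f$. The image of this ball contains a ball of radius $\rho/\Lambda^2$, and hence a ball of radius $\rho/\Lambda^3$ which is good for $g$. The preimage of the latter contains a ball of radius $\rho/\Lambda^4$. On it the chain rule gives $\|\nabla d(g\circ f)\|\leq(\Lambda^3+\Lambda^2)/\delta$.

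Likewise, every ball of radius $\rho\leq\delta$ contains a ball of radius $\rho/\Lambda^3$ whose preimage lies in a ball which is good for $f$. There $\|\nabla d(f^{-1})\|\leq\Lambda^4/\delta$.
\end{proof}

We also use the {\it Gluing Principle\/}: a continuous map on $M$ which is $K$-Lipschitz on each member of a finite closed cover is $K$-Lipschitz. This follows by restricting the map to minimizing geodesics; compare~\cite[Appendix B]{FHT}.

\subsection{The Improvement Theorem.}
Call $(f,\xi,\Lambda,\delta)$ {\it admissible\/} if $f$ is a $\mu$-preserving $(\Lambda,\delta)$-tame homeomorphism and $\xi$ is a $\delta$-itinerary for $f$.

\begin{theorem}[Improvement Theorem]\label{thm:improve}
There is an integer $c=c(d)$ with the following property. Let $(f,\xi,\Lambda,\delta)$ be admissible, with $\Lambda^c\delta\leq1$, and let $A\subset X$ be measurable. Then there are admissible quadruples $(f',\xi',\Lambda',\delta')$, with $\delta'$ arbitrarily small and
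\[
2\Lambda\leq\Lambda'\leq\bigl(\log(1/\delta')\bigr)^c,
\]
such that
\begin{enumerate}
\item[(a)] $d_0(f,f')\leq\Lambda^c\delta$;
\item[(b)] if $t=d_M(x,y)\in[\delta',\delta]$, then $d_M(f'^{\pm1}(x),f'^{\pm1}(y))\leq\bigl(\Lambda\log(1/t)\bigr)^c\,t$;
\item[(c)] there is a union $U$ of cells of $\cC(\delta')$ such that, for all $x\in X$ outside a set of measure at most $3/\Lambda$,
\[
\xi'(x)\subset\xi(x)\qquad\text{and}\qquad x\in A\iff\xi'(x)\subset U .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The plan is as follows. We first perturb $f$ so that it permutes small cubes rigidly. Inside these cubes we realize $N$ levels of the two tree automorphisms of Lemma~\ref{lem:factor}. For each automorphism, every new move takes place where the earlier ones are rigid, so the Lipschitz constants do not multiply. The result follows $T$ on most of the volume, and the Recoding Lemma takes care of the rest.

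None of the exponents $O(1)$ below depends on $c$. We take $c$ larger than all of them.

\smallskip\noindent
{\sl The first subdivision:\/}
Let $v=v(\delta)$. By comparing volumes, each cell of $\cC(\delta)$ has at most $D$ successors and at most $D$ predecessors for the relation $\to$, where $D=\Lambda^{O(1)}$ is an integer and $D\geq\Lambda$. Put
\[
\delta_0=\delta,\qquad\delta_1=\delta/D^2,\qquad L=D^{2d},\qquad w=\frac{v}{(1-1/\Lambda)L}.
\]
Each cell of $\cC(\delta)$ consists of $L$ cells of $\cC(\delta_1)$. Since $\Lambda^c\delta\leq1$, we have $Lv^2\leq1$.

The matrix $P(C,C')=\mu(C\cap f^{-1}C')/v$ is doubly stochastic. Call two distinct cells {\it related\/} if they have a common predecessor. A cell is related to fewer than $D^2$ others. Let $W$ be the symmetric stochastic matrix whose off-diagonal entries are $D^{-2}$ for related cells and zero otherwise. Its diagonal entries are at least $D^{-2}$. Hence $(PW)(C,C')\geq D^{-2}$ whenever $C\to C'$.

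All row and column sums of the matrix $L\bigl((1-1/\Lambda)P+PW/\Lambda\bigr)$ equal $L$. We can round each non-integer entry up or down without changing these sums. (If there are non-integer entries, some of them form a cycle in the bipartite graph of rows and columns. Add and subtract a common amount alternately along the cycle until one entry becomes an integer, and repeat.) The resulting non-negative integer matrix $J$ satisfies
\[
J(C,C')\geq(1-1/\Lambda)LP(C,C')+3\qquad\text{whenever }C\to C',
\]
because $L/(\Lambda D^2)\geq4$. Choose a permutation $\sigma$ of $\cC(\delta_1)$ that sends exactly $J(C,C')$ subcells of $C$ into $C'$, for all $C$ and $C'$. If $J(C,C')>0$, then $C'$ is equal or related to a successor of $C$. Therefore
\begin{equation}\label{eq:close}
\mathrm{dist}\bigl(f(E),\sigma E\bigr)\leq\Lambda^{O(1)}\delta_1\qquad\text{for all }E\in\cC(\delta_1).
\end{equation}

For $C\to C'$, split $\{\xi=C,\ \xi\circ T=C'\}$ into its parts inside and outside $A$, and cut these into pieces of measure at most $w$. By~\eqref{eq:itin}, the number of pieces needed is at most
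\[
2+(1-1/\Lambda)L\bigl(P(C,C')+v^2\bigr)\leq J(C,C').
\]
Label the pieces by distinct subcells of $C$ that $\sigma$ sends into $C'$. We obtain a partition $\cQ$ of $X$, labelled by a map $\Phi_1\colon X\to\cC(\delta_1)$ with
\begin{equation}\label{eq:first}
\Phi_1(x)\subset\xi(x),\qquad\sigma\Phi_1(x)\subset\xi(Tx).
\end{equation}
By~\eqref{eq:first}, the value $\Phi_1(x)$ leaves at most $L$ possibilities for each of $\Phi_1(Tx)$ and $\Phi_1(T^{-1}x)$. So $\cQ$ satisfies the hypotheses of the Slicing Lemma. Let $U$ be the union of the cells $\Phi_1(x)$ with $x\in A$. Then $x\in A$ if and only if $\Phi_1(x)\subset U$.

\smallskip\noindent
{\sl Support of the perturbation:\/}
For $n\geq1$ put
\[
k_n=(Ln)^4,\qquad b_n=k_n^d\geq(Ln)^7,\qquad\delta_{n+1}=\delta_n/(k_n+2).
\]
For all $n\geq0$ we then have
\begin{equation}\label{eq:scales}
e\leq\delta_n/\delta_{n+1}\leq(\Lambda(n+1))^{O(1)},\qquad\log(1/\delta_n)\geq n+1 .
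\end{equation}

We define families $\Omega_n\subset\cC(\delta_n)$ inductively, starting with $\Omega_0=\cC(\delta)$. The {\it core\/} of $C\in\Omega_n$ is the cube $C^\flat=\frac{k_n}{k_n+2}C$ if $n\geq1$, and $C^\flat=C$ if $n=0$. The {\it children\/} of $C$ are the cells of $\cC(\delta_{n+1})$ contained in $C^\flat$, and $\Omega_{n+1}$ is the set of all children of members of $\Omega_n$. Thus $\Omega_1=\cC(\delta_1)$, and each $C\in\Omega_n$ has $b_n$ children, where $b_0=L$.

Apply Lemma~\ref{lem:slicing} to $\cQ$, and then Lemma~\ref{lem:factor} with $\Phi_0=\xi$. This yields maps $\Phi_n,\Psi_n$ and permutations $\pi_n$.

\smallskip\noindent
{\sl Construction of the perturbation:\/}
We construct $\mu$-preserving homeomorphisms $h_n$ such that
\begin{equation}\label{eq:rigid}
h_n\text{ maps }C^\flat\text{ rigidly onto }(\pi_nC)^\flat,\qquad\text{for all }C\in\Omega_n .
\end{equation}
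Let $h_0=\id$. By~\eqref{eq:close}, Proposition~\ref{prop:lax} applies to $f$ and $\sigma$ on the grid $\cC(\delta_1)$, with $\Lambda^{O(1)}$ in place of $\Lambda$. It provides a map $h_1$ satisfying~\eqref{eq:rigid}, with bi-Lipschitz constant at most $\Lambda^{O(1)}$ and with $d_0(f,h_1)\leq\Lambda^{O(1)}\delta$. Moreover, $h_1$ is $(\Lambda_*,\delta_1)$-tame for some $\Lambda_*$.

Suppose that $h_n$ has been constructed. By~\eqref{eq:rigid} and the symmetry of the subdivision, $h_n$ maps the grandchildren of each $C\in\Omega_n$ rigidly onto the grandchildren of $\pi_nC$. Let $\bar\pi$ be the permutation of $\Omega_{n+2}$ so induced. By Lemma~\ref{lem:factor}(iii), $\bar\pi^{-1}\pi_{n+2}$ permutes the grandchildren of each $C$ among themselves. Extend it by the identity to $\cC(\delta_{n+2})$, and apply Proposition~\ref{prop:blocks}, taking the cores of level $n$ as blocks.

We get a $\mu$-preserving, $((\Lambda(n+1))^{O(1)},\delta_{n+2})$-tame map $g_n$. It preserves each core of level $n$, it is the identity off their interiors, and it permutes the cores of level $n+2$ rigidly according to $\bar\pi^{-1}\pi_{n+2}$. Then $h_{n+2}=h_n\circ g_n$ satisfies~\eqref{eq:rigid}.

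Let $F_n=h_n\circ h_{n+1}$ for even $n$, and $F_n=h_{n+1}\circ h_n$ for odd $n$. Take any even $N\geq\max(2\Lambda,\Lambda_*)$ and define
\[
f'=F_N,\qquad\delta'=\delta_N,\qquad\Lambda'=N^c .
\]
By~\eqref{eq:scales}, $2\Lambda\leq\Lambda'\leq(\log(1/\delta'))^c$, and $\delta'\to0$ as $N\to\infty$.

\smallskip\noindent
{\sl Size of the perturbation:\/}
Off the cores of level $n$, the map $h_{n+2}$ equals $h_n$. On each of these cores it equals $g_n$ followed by a rigid map. By induction, for $n\leq N+1$, the restriction of $h_n$ to any cell of $\cC(\delta_{N+1})$ is the identity, or $h_1$, or a {\it single\/} map $g_j$, $j\leq n-2$, followed by a rigid map. This has two consequences.

First, by the Gluing Principle, applied to $h_n$ and to $h_n^{-1}$, the bi-Lipschitz constant of $h_n$ is at most $(\Lambda(n+1))^{O(1)}$. The same type of bound follows for $F_n$, $n\leq N$.

Second, a ball of radius $\rho\leq\delta_{N+1}$ contains a ball of radius $\rho/\Lambda$ lying in one cell of $\cC(\delta_{N+1})$. So $h_N$ and $h_{N+1}$ are $(N^{O(1)},\delta_{N+1})$-tame. By Lemma~\ref{lem:composition} and~\eqref{eq:scales}, $f'$ is $(N^{O(1)},\delta_N)$-tame, and hence $(\Lambda',\delta')$-tame.

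Next, $h_n$ and $h_{n+2}$ map each core of level $n$ onto the same core, and they agree elsewhere. Thus $d_0(h_n,h_{n+2})\leq\Lambda\delta_n$. Summing over indices of the same parity and using the Lipschitz bounds for $h_n^{\pm1}$ and $h_{n+1}^{\pm1}$, we obtain
\begin{equation}\label{eq:tail}
d_0(F_n,f')\leq(\Lambda(n+1))^{O(1)}\delta_n\qquad(0\leq n\leq N).
\end{equation}
Since $F_0=h_1$, this proves (a). For (b), choose $n<N$ with $\delta_{n+1}\leq t\leq\delta_n$. By~\eqref{eq:tail} and~\eqref{eq:scales},
\[
d_M(f'^{\pm1}(x),f'^{\pm1}(y))\leq(\Lambda(n+1))^{O(1)}(t+\delta_n)\leq\bigl(\Lambda\log(1/t)\bigr)^{O(1)}t .
\]

\smallskip\noindent
{\sl The new itinerary:\/}
Let $y\in Y$ and $E=\Phi_{N+1}(y)$. By~\eqref{eq:rigid} and Lemma~\ref{lem:factor}(iv), $h_{N+1}$ maps $E^\flat$ into $\Psi_{N+1}(Sy)\subset\Psi_N(Sy)^\flat$, and $h_N$ maps this last cube into $\Phi_N(Sy)$. Hence
\begin{equation}\label{eq:follow}
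E^\flat\subset\Phi_N(y)\cap f'^{-1}\bigl(\Phi_N(Sy)\bigr).
\end{equation}
The measure of this core is
\[
\mu(E^\flat)=\frac{v}{L\,b_1\cdots b_N}\prod_{n=1}^{N+1}\Bigl(\frac{k_n}{k_n+2}\Bigr)^d\geq\Bigl(1-\frac1L\Bigr)\Bigl(1-\frac1\Lambda\Bigr)\frac{w}{b_1\cdots b_N}.
\]
Since $L\geq\Lambda^4$, Lemma~\ref{lem:slicing}(ii) gives $(1-2/\Lambda)\,\lambda\{\Phi_{N+1}=E\}\leq\mu(E^\flat)$.

Fix $C,C'\in\cC(\delta_N)$, and sum the last inequality over the values $E$ taken by $\Phi_{N+1}$ on the set $\{\Phi_N=C,\ \Phi_N\circ S=C'\}$. The cores $E^\flat$ are disjoint, so~\eqref{eq:follow} yields
\[
(1-2/\Lambda)\,\lambda\{\Phi_N=C,\ \Phi_N\circ S=C'\}\leq\mu(C\cap f'^{-1}C').
\]
The Recoding Lemma, with $\varepsilon=2/\Lambda$ and $\eta=1/\Lambda$, now provides a $\delta'$-itinerary $\xi'$ for $f'$. Outside a set of measure at most $3/\Lambda$ we have, for some $\tau$,
\[
\xi'(x)=\Phi_N(x,\tau)\subset\Phi_1(x)\subset\xi(x).
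\]
This proves (c).
\end{proof}

\subsection{Realization of aperiodic transformations.}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Let $\kappa=c^2+c+1$, with $c$ as in Theorem~\ref{thm:improve}. Let $f$ be a $\mu$-preserving $C^\infty$ diffeomorphism. For Theorem~\ref{thm:A} one may take $f=\id$.

\smallskip\noindent
{\sl Setup:\/}
Let $A_1,A_2,\dots$ be measurable sets that separate the points of $X$, each listed infinitely often. Fix $\Lambda_1>\Lambda_0$ such that $f_1=f$ is $(\Lambda_1,1)$-tame. Let $r_1\leq e^{-\kappa}$ be the reciprocal of a large integer, and let $\xi_1$ be an $r_1$-itinerary for $f_1$.

We apply Theorem~\ref{thm:improve} repeatedly, using the set $A_j$ at the $j$th step. Taking each scale small enough, we obtain admissible quadruples $(f_j,\xi_j,\Lambda_j,r_j)$, with $r_j$ decreasing and $\Lambda_{j+1}\geq2\Lambda_j$, such that
\[
\Lambda_j\leq\bigl(\log(1/r_j)\bigr)^c,\qquad s_j:=r_j\bigl(\log(1/r_j)\bigr)^{c^2}\leq1,\qquad s_{j+1}\leq s_j/2 .
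\]
Note that $\Lambda_j^cr_j\leq s_j\leq1$, so the induction can always continue. By (a), the maps $f_j$ converge in the metric $d_0$ to a $\mu$-preserving homeomorphism $F$, and $d_0(f_j,F)\leq2s_j$.

\smallskip\noindent
{\sl Size of the perturbation:\/}
Let $0<t=d_M(x,y)\leq r_1$, and choose $j$ with $r_{j+1}\leq t\leq r_j$. The function $t(\log(1/t))^{s}$ is increasing on $(0,e^{-\kappa}]$ for $0\leq s\leq\kappa$. So (b) gives
\[
d_M(F^{\pm1}(x),F^{\pm1}(y))\leq\bigl(\Lambda_j\log(1/t)\bigr)^ct+4s_{j+1}\leq5t\bigl(\log(1/t)\bigr)^{\kappa-1}.
\]
This implies the modulus of continuity in Theorem~\ref{thm:A}.

Now consider the difference quotient in the definition of $\|F^{\pm1}-f^{\pm1}\|_\kappa$. For $t\leq r_1$ it is at most $(5+\Lambda_1)/\log(1/r_1)$, by the last estimate. For $t\geq r_1$ its numerator is at most $4s_1$, while $\omega_\kappa(t)\geq r_1(\log(1/r_1))^\kappa$ if $r_1$ is small. So in that range it is at most $4/\log(1/r_1)$. Since $\Lambda_1$ was fixed before $r_1$, the inequality in Theorem~\ref{thm:B} holds once $r_1$ is small enough.

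\smallskip\noindent
{\sl The isomorphism:\/}
We have $\sum_j3/\Lambda_j<\infty$. By (c) and the Borel--Cantelli lemma, for almost every $x\in X$ and all large $j$,
\begin{equation}\label{eq:nested}
\xi_{j+1}(x)\subset\xi_j(x)\qquad\text{and}\qquad x\in A_j\iff\xi_{j+1}(x)\subset U_j ,
\end{equation}
where $U_j$ is a union of cells of $\cC(r_{j+1})$. Let $\varphi(x)$ be the point to which the cells $\xi_j(x)$ shrink. The map $\varphi$ is measurable. As $f_j(\xi_j(x))$ meets $\xi_j(Tx)$ and $f_j\to F$ uniformly, we get $F\circ\varphi=\varphi\circ T$ almost everywhere.

By~\eqref{eq:marginal}, $\int\psi\circ\varphi\,d\nu\leq\int\psi\,d\mu$ for every continuous $\psi\geq0$. Both measures are probabilities, so $\varphi_*\nu=\mu$.

In particular, for almost every $x$ the point $\varphi(x)$ lies on the boundary of no cell of any grid. For such $x$, \eqref{eq:nested} says that $x\in A_j$ if and only if $\varphi(x)\in U_j$, for all large $j$. By the choice of the sets $A_j$, the map $\varphi$ is injective on a set of full measure. An injective measure-preserving map between standard probability spaces is an isomorphism. Hence $F$ is a model of $T$.
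\end{proof}

\section{Concluding Remarks and Open Problems}\label{sec:remarks}

\begin{enumerate}
\item The hypothesis $d\geq2$ is necessary. In a suitable coordinate, a $\mu$-preserving homeomorphism of the circle is a rotation or a reflection.
\item We have not tried to optimize $\kappa$. Can one take $\kappa=1$? Does Theorem~\ref{thm:A} hold for every concave modulus $\omega$ with $\omega(t)/t\to\infty$ as $t\to0$? Our construction leaves gaps between the cubes of level $n$, with summable relative widths, and the cost of a move grows as the gaps narrow. So a further idea seems to be needed.
\item Does every aperiodic ergodic transformation of finite entropy have a bi-Lipschitz model, or a $C^1$ model? Theorem~\ref{thm:A} and the example of~\cite{OAI} do not decide this.
\item Are there analogues of Theorem~\ref{thm:A} for flows and for $\mathbb{Z}^2$-actions? For $\mathbb{Z}^2$-actions, Katok and Thouvenot~\cite{KT} found obstructions to Lipschitz realization that come from slow entropy.
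\end{enumerate}

\appendix

\section{Basic Moves}\label{app:moves}

The moves below are of familiar kinds. What we need is that all their bounds are polynomial, with exponents that depend only on $d$. Twists along ellipses, similar to those in the first proof, are used in~\cite[Section 3]{AABT}.

\begin{lemma}[Basic Move 1 -- Moving Points in a Cube]\label{lem:move1}
Let $(p_i)$ and $(q_i)$, $1\leq i\leq n$, be two families of points in $[0,1]^d$. Assume that each family is $1/\Lambda$-separated and lies at distance at least $1/\Lambda$ from the boundary. Then there is a volume-preserving $C^\infty$ diffeomorphism $g$, supported in $(0,1)^d$, which is the translation by $q_i-p_i$ on $B(p_i,\Lambda^{-O(1)})$ for each $i$, and which satisfies $\|Dg^{\pm1}\|,\|D^2g\|\leq\Lambda^{O(1)}$.
\end{lemma}

\begin{proof}
We have $n\leq\Lambda^{O(1)}$. Put $\gamma=1/(8n\Lambda)$. Choose successively points $p_i'=p_i+t_ie_1$, with $0\leq t_i\leq1/(4\Lambda)$, whose first coordinates are $\gamma$-separated. This is possible because each earlier point excludes an interval of values of $t_i$ of length $2\gamma$. In the same way choose $q_i'=q_i+t_i'e_2$ with $\gamma$-separated second coordinates. Let $z_i$ be $p_i'$ with its second coordinate replaced by that of $q_i'$. We move the points in four rounds, along the segments
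\[
p_i\longrightarrow p_i'\longrightarrow z_i\longrightarrow q_i'\longrightarrow q_i .
\]
In each round the $n$ segments are at distance at least $\gamma$ from one another and from the boundary. So it is enough to treat one segment $[a,b]$, of length $l\geq0$, by a map supported in its open $\gamma/2$-neighbourhood.

For $0<s\leq1$, let $\tau_s$ rotate each $x\in\mathbb{R}^d$ in the first two coordinates through an angle that depends smoothly on $|x|$. We take the angle to be $\pi$ for $|x|\leq1-s/2$ and zero for $|x|\geq1$. The map $\tau_s$ preserves volume, and we can arrange that the first two derivatives of $\tau_s^{\pm1}$ are at most $O(1)s^{-2}$.

Take the ellipsoid centred at the midpoint of $[a,b]$ whose first semi-axis lies along the segment and has length $l/2+\gamma/4$, and whose other semi-axes have length $\gamma/4$. Conjugate $\tau_s$, with $s=\gamma/(2l+\gamma)$, by the affine map that takes the unit ball to this ellipsoid, axis by axis. On $B(a,\Lambda^{-O(1)})$ the result is an isometric half-turn taking $a$ to $b$. Follow it by a copy of $\tau_1$ in $B(b,\gamma/4)$ that rotates in the same plane. The composition is a translation on $B(a,\Lambda^{-O(1)})$, and it has the required support and bounds.
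\end{proof}

\begin{lemma}[Basic Move 2 -- Moving Points in $M$]\label{lem:move2}
There is $R_0>0$, depending only on $(M,\mu,d_M)$, with the following property. Let $R\leq R_0$, and let $(p_i)$ and $(q_i)$ be two $R/\Lambda$-separated families in $M$ with $d_M(p_i,q_i)\leq R$. Then there is a $\mu$-preserving $C^\infty$ diffeomorphism $g$ such that $g(p_i)=q_i$ for all $i$, and
\[
\|dg^{\pm1}\|\leq\Lambda^{O(1)},\qquad\|\nabla dg\|\leq\Lambda^{O(1)}/R,\qquad d_0(g,\id)\leq O(1)R .
\]
\end{lemma}

\begin{proof}
Take two antipodal points of the sphere of radius $R/(8\Lambda)$ about $p_i$. At least one of them, say $z_i$, is at distance at least $R/(8\Lambda)$ from all the $q_j$. We may move $(p_i)$ to $(z_i)$, and then $(z_i)$ to $(q_i)$. Thus, after changing $R$ and $\Lambda$ by bounded factors, we may assume that the $p_i$ and $q_i$ together form an $R/\Lambda$-separated family $\Sigma$.

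Fix a finite atlas of $2$-bi-Lipschitz charts, in each of which $\mu$ has constant density. Take a maximal $R$-separated subset of $M$, and assign each index $i$ to a point $y$ of this subset with $d_M(p_i,y)\leq R$. In a chart containing $B(y,100\sqrt d\,R)$, take a cube $K_y$ centred at $y$ with half-side between $5R$ and $6R$. It contains $p_i$ and $q_i$ for all $i$ assigned to $y$. Only $\Lambda^{O(1)}$ points of $\Sigma$ lie in that ball, so we can choose the half-side so that $\partial K_y$ is at distance at least $R\Lambda^{-O(1)}$ from $\Sigma$.

Each $K_y$ meets $O(1)$ of the others. Colour the cubes with $O(1)$ colours, so that cubes of the same colour are disjoint. Place a marker at each $p_i$ and treat the colours in turn. In each cube $K_y$ of the current colour, use Lemma~\ref{lem:move1}, rescaled, to send the markers assigned to $y$ to their targets while fixing the other markers in $K_y$. This is legitimate because between rounds the markers always occupy distinct points of $\Sigma$. We compose only $O(1)$ diffeomorphisms, so the bounds follow from the chain rule.
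\end{proof}

The next move is a volume-preserving, quantitative form of the blow-up construction in~\cite{FHT}.

\begin{lemma}[Basic Move 3 -- Straightening]\label{lem:move3}
Let $h\colon B(0,1)\to\mathbb{R}^d$ be a $C^\infty$ embedding with $\det Dh\equiv1$ and $h(0)=0$. Assume that $\|Dh(0)^{\pm1}\|\leq\Lambda$ and $\|D^2h\|\leq\Lambda$. Then there is a volume-preserving $C^\infty$ diffeomorphism $g$, supported in $B(0,1)$ and with bi-Lipschitz constant at most $\Lambda^{O(1)}$, such that $h\circ g=\id$ on $B(0,\Lambda^{-O(1)})$.
\end{lemma}

\begin{proof}
We first recall how to cut off a divergence-free field $Z$ on $B(0,r)$ with $Z(0)=0$. The radial homotopy formula gives a form $\beta$ with $d\beta=\iota_Z\mathrm{vol}$ and
\[
r^{-2}\|\beta\|+r^{-1}\|D\beta\|\leq O(1)\|DZ\| .
\]
Let $\zeta$ be a standard bump function, supported in $B(0,r)$ and equal to one on $B(0,r/2)$. Define $\tilde Z$ by $\iota_{\tilde Z}\mathrm{vol}=d(\zeta\beta)=\zeta\,\iota_Z\mathrm{vol}+d\zeta\wedge\beta$. Then $\tilde Z$ is divergence-free, equals $Z$ on $B(0,r/2)$, and satisfies $\|D\tilde Z\|\leq O(1)\|DZ\|$.

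Let $G=Dh(0)$. By the polar decomposition, $G=e^{B_1}e^{B_2}$, where $B_1$ is skew-symmetric with $\|B_1\|\leq\pi$, and $B_2$ is symmetric and trace-free with $\|B_2\|\leq\log\Lambda$. Cut off these two linear fields in $B(0,1)$ and compose their time-one maps. The resulting diffeomorphism $g_1$ equals $G$ on $B(0,1/(2\Lambda))$. By Gr\"onwall's inequality its bi-Lipschitz constant is at most $\Lambda^{O(1)}$.

Next let $u=G^{-1}h$ and $r=1/(10\Lambda^2)$. The maps $u_t(x)=u(tx)/t$, with $u_0=\id$, form a smooth isotopy of volume-preserving embeddings. On $B(0,r)$ we have
\[
\|Du_t-I\|\leq1/10,\qquad\|\partial_tDu_t\|\leq1/10 .
\]
So the field $Z_t=(\partial_tu_t)\circ u_t^{-1}$ is defined on $B(0,r/2)$. It is divergence-free, it vanishes at the origin, and $\|DZ_t\|\leq1/9$. Cut it off in $B(0,r/2)$ and let $g_2$ be the time-one map. Then $g_2$ has bi-Lipschitz constant $O(1)$ and equals $u$ on $B(0,r/8)$.

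Thus $g_1\circ g_2=h$ on $B(0,r/8)$. The image of this ball under $h$ contains $B(0,r/(16\Lambda))$, so $g=(g_1\circ g_2)^{-1}$ is as required.
\end{proof}

\section{Mapping Cubes onto Cubes}\label{app:cubes}

The basic moves are rigid only on tiny cubes. We enlarge these cubes by a conjugation. The conjugating map does not preserve volume, but the conjugated map does.

\begin{lemma}[Inflation Principle]\label{lem:inflation}
Let $1/\Lambda\leq a<b\leq1-1/\Lambda$. There is a $(\Lambda^{O(1)},\delta)$-tame homeomorphism $\Theta$, which preserves each cell of $\cC(\delta)$ and fixes its boundary pointwise, with the following property. Let $\pi$ be a permutation of $\cC(\delta)$, and let $g$ be a $\mu$-preserving homeomorphism that maps $aC$ rigidly onto $a(\pi C)$ for every cell $C$. Then $\Theta\circ g\circ\Theta^{-1}$ preserves $\mu$ and maps $bC$ rigidly onto $b(\pi C)$ for every $C$.
\end{lemma}

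\begin{proof}
Identify each cell with $[-1,1]^d$, and put $\Theta(x)=\vartheta(s)\,x/s$, where $s=\max_i|x_i|$ and
\[
\vartheta(s)=\frac ba\,s\quad(s\leq a),\qquad\vartheta(s)^d=b^d+\frac{1-b^d}{1-a^d}\,(s^d-a^d)\quad(s\geq a).
\]
In these coordinates $\Theta$ is smooth off the hyperplanes $x_i=\pm x_j$ and $x_i=\pm a$. Off these hyperplanes its first two derivatives, and the inverse of its first derivative, are bounded by $\Lambda^{O(1)}$. Every Euclidean ball contains a ball of comparable radius that avoids these $O(1)$ hyperplanes. Together with the Gluing Principle, this gives tameness.

The Jacobian of $\Theta$ equals $(b/a)^d$ on $\bigcup_CaC$, and equals $(1-b^d)/(1-a^d)$ almost everywhere else. It is therefore $g$-invariant. Hence $\mu(\Theta(gE))=\mu(\Theta E)$ for all Borel sets $E$, which says that $\Theta\circ g\circ\Theta^{-1}$ preserves $\mu$. The last assertion holds because $\Theta\colon aC\to bC$ is the same homothety in every cell.
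\end{proof}

Exchanging cubes by volume-preserving maps is a standard tool; see~\cite{AK}, and~\cite{GH} for a nested construction. Here is the quantitative version that we use.

\begin{proposition}\label{prop:blocks}
Consider cubes in $M$ with disjoint interiors, called blocks, each a union of at most $\Lambda$ cells of $\cC(\delta)$. Let $\pi$ be a permutation of $\cC(\delta)$ that preserves each block and fixes all other cells. Then there is a $\mu$-preserving $(\Lambda^{O(1)},\delta)$-tame homeomorphism that preserves each block, is the identity off their interiors, and maps $(1-1/\Lambda)C$ rigidly onto $(1-1/\Lambda)\pi C$ for every cell $C$.
\end{proposition}

\begin{proof}
In each block use Lemma~\ref{lem:move1}, rescaled, to send the centre of each cell $C$ to the centre of $\pi C$. Extend by the identity. This gives a $\mu$-preserving $(\Lambda^{O(1)},\delta)$-tame diffeomorphism that translates $aC$ onto $a(\pi C)$ for all $C$, where $a=\Lambda^{-O(1)}$. Now apply Lemmas~\ref{lem:inflation} and~\ref{lem:composition}.
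\end{proof}

Lax~\cite{Lax} showed that volume-preserving homeomorphisms are close to permutations of cubes. The last proposition passes from such a permutation back to a homeomorphism, at polynomial cost.

\begin{proposition}\label{prop:lax}
Let $f$ be $\mu$-preserving and $(\Lambda,\delta)$-tame, with $\Lambda^3\delta\leq1$. Let $\sigma$ be a permutation of $\cC(\delta)$ such that $\mathrm{dist}(f(C),\sigma C)\leq\Lambda\delta$ for all $C$. Then there is a $\mu$-preserving homeomorphism $h$ such that
\begin{enumerate}
\item[(i)] $h$ maps $(1-1/\Lambda)C$ rigidly onto $(1-1/\Lambda)\sigma C$ for every cell $C$;
\item[(ii)] the bi-Lipschitz constant of $h$ is at most $\Lambda^{O(1)}$, and $d_0(f,h)\leq\Lambda^{O(1)}\delta$;
\item[(iii)] $h$ is $(\Lambda_*,\delta)$-tame for some $\Lambda_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $o_C$ be the centre of the cell $C$. By tameness, $\frac12C$ contains a ball of radius $\delta\Lambda^{-O(1)}$, with centre $p_C$ say, on which $f$ is smooth and $\|\nabla df\|\leq\Lambda/\delta$. Each of the families $(o_C)$, $(p_C)$ and $(f(p_C))$ is $\delta/\Lambda^2$-separated. Moreover,
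\[
d_M(o_C,p_C)\leq R,\qquad d_M(f(p_C),o_{\sigma C})\leq R,\qquad\text{where }R=\Lambda^2\delta\leq1/\Lambda\leq R_0 .
\]
Lemma~\ref{lem:move2} gives diffeomorphisms $g_1$ and $g_2$ with $g_1(o_C)=p_C$ and $g_2(f(p_C))=o_{\sigma C}$ for all $C$.

The map $\tilde h=g_2\circ f\circ g_1$ sends $o_C$ to $o_{\sigma C}$. There is a coordinate ball in $C$, centred at $o_C$ and of radius $\delta\Lambda^{-O(1)}$, on which $\tilde h$ is smooth, takes values in $\sigma C$, and has second derivative at most $\Lambda^{O(1)}/\delta$. In the coordinates of the two cells, the Jacobian determinant of $\tilde h$ on this ball is identically $1$ or identically $-1$. Rescale, and in the second case reflect one coordinate of $\sigma C$. Then Lemma~\ref{lem:move3} applies, with $\Lambda^{O(1)}$ in place of $\Lambda$.

Doing this in every cell, we obtain a $\mu$-preserving diffeomorphism $g_3$ supported in these balls. For some $a=\Lambda^{-O(1)}$, the map $\tilde h\circ g_3$ sends $aC$ rigidly onto $a(\sigma C)$ for every $C$. Take $\Theta$ from Lemma~\ref{lem:inflation}, with $b=1-1/\Lambda$, and set
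\[
h=\Theta\circ g_2\circ f\circ g_1\circ g_3\circ\Theta^{-1}.
\]
Then $h$ preserves $\mu$ and satisfies (i). Each factor has bi-Lipschitz constant at most $\Lambda^{O(1)}$, and each factor other than $f$ moves points by at most $\Lambda^{O(1)}\delta$. This gives (ii). Finally, every smooth diffeomorphism is tame for some constant, so (iii) follows from Lemma~\ref{lem:composition}.
\end{proof}

\end{document}
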